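\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\lead}{lead}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Sk}{Sk}

\begin{document}

\title{Boundedness of twisted anti-canonical volumes of singular pairs}
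\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be an $n$-dimensional variety of $\epsilon$-Fano type. We prove that $\Vol(D-K_X)\leq C_n\epsilon^{-(2^n-n-1)}h^0(X,D)$ for every effective Weil divisor $D$. The case $D=0$ is the Weak Borisov--Alexeev--Borisov Conjecture with the optimal exponent. The inequality follows from a theorem on $\epsilon$-lc pairs which has no Fano hypothesis and whose order is optimal in $\epsilon$ and $h^0(X,D)$ simultaneously.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
All varieties are defined over $\bC$. Our references for the minimal model program and for positivity are \cite{KM} and \cite{La}.

\begin{definition}
By a \emph{pair} $(X,B)$ we mean a normal projective variety with a $\bQ$-divisor $B\geq0$ for which $K_X+B$ is $\bQ$-Cartier. Let $0<\epsilon\leq 1$. The pair is \emph{$\epsilon$-lc} (resp. \emph{$\epsilon$-klt}) if every prime divisor on or over $X$ has log discrepancy $\geq\epsilon$ (resp. $>\epsilon$). If $(X,B)$ is $\epsilon$-klt and $-(K_X+B)$ is ample for some $B$, then $X$ is said to be \emph{of $\epsilon$-Fano type}.
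\end{definition}

The volume of a Weil divisor $L$ on an $n$-fold is $\Vol(L)=\limsup n!\,h^0(mL)/m^n$. Pseudo-effectivity of a Weil divisor is tested on a small $\bQ$-factorialization.

The Weak BAB Conjecture asserts that $\Vol(-K_X)$ is bounded on varieties of $\epsilon$-Fano type of dimension $n$. It was proved by Alexeev \cite{Al} for $n=2$, by Jiang \cite{Ji} for $n=3$, and by Birkar \cite{Bi1,Bi2} in general. Jiang and Zou \cite{JZ} obtained the bound $3200/\epsilon^4$ for $n=3$ and $\epsilon<1/3$. Recently Bie, Du, and Yu \cite{BDY} proved
\begin{equation}\label{bdy}
\Vol(-K_X)\leq C_n\,\epsilon^{-(2^n-n-1)}
\end{equation}
in every dimension. Examples of Ambro \cite{Am} show that this exponent is optimal.

For toric varieties, \eqref{bdy} is a statement about polytopes with one interior lattice point. Much more is true for polytopes. The volume of a lattice polytope with $h\geq1$ interior lattice points is bounded in terms of $h$ and the dimension, by Hensley \cite{He} and Lagarias--Ziegler \cite{LZ}, and the bound can be taken linear in $h$, by Pikhurko \cite{Pi}. Interior lattice points correspond to sections of $K_X+L$, and for $L=-K_X$ there is exactly one. This suggests that \eqref{bdy} is the first case of an inequality between $\Vol(L)$ and $h^0(K_X+L)$. Our main theorem is this inequality.

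\begin{thm}\label{main}
Fix an integer $n>0$ and a number $\rho\geq1$. There is a number $C(n,\rho)$ for which the following holds. Let $(X,B)$ be an $\epsilon$-lc pair of dimension $n$, and let $D$ be an effective integral Weil divisor such that $D-(K_X+B)$ is $\bQ$-Cartier and nef. Suppose that
\begin{equation}\label{rho}
\Vol(2D-K_X)\leq\rho\Vol(D-K_X).
\end{equation}
Then
$$
\Vol(D-K_X)\leq C(n,\rho)\,\epsilon^{-(2^n-n-1)}\,h^0(X,D).
$$
\end{thm}

If $-K_X$ is pseudo-effective, then \eqref{rho} holds with $\rho=2^n$, so the constant depends only on $n$. Note that no multiple of $D$ is taken on the right-hand side, and that $|D|$ may consist of a single divisor.

\begin{cor}\label{cor}
There is a number $C_n$, depending only on $n$, such that the following statements hold in dimension $n$.
\begin{enumerate}
\item If $X$ is of $\epsilon$-Fano type, then every effective integral Weil divisor $D$ on $X$ satisfies $\Vol(D-K_X)\leq C_n\epsilon^{-(2^n-n-1)}h^0(X,D)$.
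\item If $(X,B)$ is $\epsilon$-lc with $K_X+B\equiv0$, then every nef effective integral divisor $D$ satisfies $D^n\leq C_n\epsilon^{-(2^n-n-1)}h^0(X,D)$.
\item If $X$ is smooth of general type and $h^0(2K_X)>0$, then $\Vol(K_X)\leq C_nh^0(2K_X)$.
\item A polytope with vertices in $\frac1q\bZ^n$ and with $h\geq1$ points of $\bZ^n$ in its interior has volume at most $C_nq^{2^n-n-1}h$.
\end{enumerate}
\end{cor}

The case $D=0$ of (1) is \eqref{bdy}, which we do not use. For all positive integers $q$ and $h$, Example \ref{sharp} gives data as in Theorem \ref{main} with $\rho=2^n$, $\epsilon=1/q$, $h^0(D)=h$, and $\Vol(D-K_X)\geq(h+1)q^{2^n-n-1}$. Thus for $\rho\geq2^n$ the theorem is optimal up to the constant.

Two questions remain open here. We do not know whether the constant can be taken independent of $\rho$. We also do not determine its best value; for toric Fano varieties and $D=0$, see \cite{Zou}.

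\section{Description of the proof}
It is convenient to work birationally. Let $\cK$ be a function field of dimension $n$. A \emph{model} is a smooth projective variety with function field $\cK$. A \emph{divisor on $\cK$} is a $\bQ$-divisor on a model, identified with its pull-backs. It is \emph{free} if it is integral and base point free. We regard $H^0(N)$ as a subspace of $\cK$. We write $Q\preceq Q'$ if $Q'-Q$ is $\bQ$-linearly equivalent to an effective divisor.

For a valuation $u=\ord_E$ and a rational $n$-form $\psi$, put $u(\psi)=\ord_E(\psi)+1$. For a divisor $P$ on $\cK$, put
$$
\cH(P)=\{\psi\mid u(\psi)+u(P)>0\text{ for all }u=\ord_E\},\qquad h(P)=\dim\cH(P).
$$
If the fractional part of $P$ has simple normal crossing (snc) support on a model $Y$, then $\cH(P)=H^0(Y,K_Y+\lceil P\rceil)$. In dimension zero, $\cH(P)=\bC$.

\begin{definition}
Let $P$ be semi-ample and big. A nonzero form $\theta$ is \emph{$\epsilon$-deep} in $P$ if $u(\theta)+u(P)\geq\epsilon$ for all $u=\ord_E$. An effective, free, and big divisor $H$ is \emph{$C_0$-adapted} to $P$ if
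$$
H^n\leq C_0h^0(H)\qquad\text{and}\qquad h(P+(n+1)H)\leq C_0H^n.
$$
\end{definition}

Depth can be checked on the prime divisors of any model on which $\dv\theta+P$ has snc support. The first step translates Theorem \ref{main} into this language.

\begin{thm}\label{reduction}
In the setting of Theorem \ref{main}, assume that $D-K_X$ is big. Then on $\bC(X)$ there are a semi-ample and big divisor $P$, an $\epsilon/2$-deep form $\theta$, a $C$-adapted divisor $H$, and a positive integer $m_0\leq C/\epsilon$ such that
\begin{enumerate}
\item $\Vol(D-K_X)\leq CH^n$ and $h(P)\leq h^0(X,D)$;
\item $H\preceq Cm_0P$ and $m_0P\preceq CH$;
\item if $l$ is a positive integer and $\cH(lP)$ defines a generically finite map, then $l\geq m_0$.
\end{enumerate}
Here $C$ is an integer depending only on $n$ and $\rho$.
\end{thm}

Jiang \cite{Ji} bounds the volume of a del Pezzo fibration by combining a threshold estimate on the fiber with the Connectedness Lemma. We follow the same plan, but we count sections instead of using connectedness. The threshold estimate that we need is the following.

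\begin{thm}\label{threshold}
Let $P$ be a semi-ample and big divisor on a function field of dimension $n\geq1$. Let $\theta$ be $\epsilon$-deep in $P$ and let $H$ be $C_0$-adapted to $P$. There is a number $c>0$, depending only on $n$ and $C_0$, such that
$$
u(\theta)+u(P)\geq\frac{c\,\epsilon^n}{H^n}\,u(\Gamma)
$$
for all $u=\ord_E$ and all effective divisors $\Gamma\preceq H$.
\end{thm}

The boundary $-\dv\theta-P$ may have negative coefficients. For effective boundaries, a qualitative bound of this kind is due to Birkar \cite{Bi2}. Estimates for signed boundaries on projective space were obtained by a projection method in \cite{Jiao,BDY}. Our argument is different. We show that a valuation computing the threshold is monomial on a subfield generated by $n$ functions of bounded degree. We then move it to a lattice point by Minkowski's theorem, in the spirit of the toric arguments of \cite{LZ,Am}.

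Finally, we use the successive minima of $H$ introduced by Ambro and Ito \cite{AI}. If they have no large gap, then $H^n$ is small. At the first large gap we find a covering family of subvarieties $F$ of controlled degree. Theorem \ref{threshold} on $F$ then allows us to lift one form from $F$ with many different orders of vanishing.

Section \ref{sec pre} collects the tools. Theorems \ref{reduction}, \ref{threshold}, and \ref{main} are proved in Sections \ref{sec red}, \ref{sec thr}, and \ref{sec main} respectively.

\section{Preliminaries}\label{sec pre}

\subsection{Volumes and degrees}
A \emph{$\bQ$-function} is an element of $\cK^*\otimes\bQ$. For a finite set $\cG$ of $\bQ$-functions, let $\pol\cG$ be the divisor on $\cK$ with $u(\pol\cG)=\max_{g\in\cG}(-u(g))$. It is semi-ample. For a nonzero finite-dimensional subspace $U\subset\cK$, we define the free divisor $\pol U$ by using a basis.

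Let $Q$ and $Q'$ be nef, with $Q$ big. Siu's inequality \cite[Theorem 2.2.15]{La} gives, for rational $a\geq0$,
\begin{equation}\label{siu}
Q'\cdot Q^{n-1}\leq aQ^n\quad\Longrightarrow\quad Q'\preceq(na+1)Q.
\end{equation}
If $H$ is free and big, then $h^0(H)\leq H^n+n$, because a nondegenerate variety has degree greater than its codimension. Applying this to $N+H$, we get for every free divisor $N$
\begin{equation}\label{h0}
N\preceq aH\quad\Longrightarrow\quad h^0(N)\leq\big((a+1)^n+n\big)H^n.
\end{equation}

\begin{lem}\label{adapted}
Let $H$ be $C_0$-adapted to $P$. Let $Y$ be a model carrying both divisors, on which the fractional part of $P$ has snc support. Then $(K_Y+\lceil P\rceil)\cdot H^{n-1}\leq2C_0H^n$. For every integer $m\geq0$, the moving part of $\cH(P+mH)$ is $\preceq CH$, and $h(P+mH)\leq CH^n$, where $C=C(n,C_0,m)$.
\end{lem}
\begin{proof}
Cut $Y$ by $n-1$ general members of $|H|$ to get a smooth curve $\gamma$. By Kawamata--Viehweg vanishing at each step, $H^0(K_Y+\lceil P\rceil+(n+1)H)$ surjects onto $H^0(K_\gamma+(\lceil P\rceil+2H)|_\gamma)$. By Riemann--Roch, the dimension of the latter space is at least half of the degree. This proves the first assertion. The others follow from \eqref{siu} and \eqref{h0}.
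\end{proof}

\subsection{Flags and lifting of forms}
We use flag valuations as in the theory of Okounkov bodies \cite{LM}. A \emph{flag} of length $r$ is a sequence $S_1,\dots,S_r$, where $S_i$ is a prime divisor on a model of $\cK_{i-1}$, with $\cK_0=\cK$ and $\cK_i=\bC(S_i)$. Choose $z_i\in\cK^*$ which restricts successively to a uniformizer of $S_i$.

For $g\in\cK^*$ there is a unique $a=\nu(g)\in\bZ^r$ such that $gz^{-a}$ restricts successively to a nonzero element $\lead(g)\in\cK_r$. These notions extend to $\bQ$-functions. For a form $\psi\neq0$ there is a unique $a=\nu(\psi)$ such that $\psi z^{-a}$ has successive simple poles along the flag. We denote its iterated residue by $\lead(\psi)$. Forms with distinct values of $\nu$ are linearly independent.

A divisor $P_0$ \emph{restricts along the flag} if its coefficient on $S_1$ is zero, the coefficient of $P_0|_{S_1}$ on $S_2$ is zero, and so on. A \emph{combination} of $\cG$ is a product $\prod_{g\in\cG}g^{t_g}$ with rational $t_g\geq0$ and $\sum t_g=1$.

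\begin{lem}\label{lift}
Let $P_0$ be a semi-ample divisor which restricts along the flag, with $P_0|_{S_r}$ big. Let $g$ be a combination of a finite set $\cG$ of $\bQ$-functions. Assume that $a=\nu(g)$ lies in $\bZ^r$ and in the interior of $\conv\nu(\cG)\subset\bR^r$. Then every nonzero element of $\cH(P_0|_{S_r}-\dv\lead(g))$ equals $\lead(\psi)$ for some $\psi\in\cH(P_0+\pol\cG)$ with $\nu(\psi)=a$.
\end{lem}
\begin{proof}
Dividing by $z^a$, we may assume that $a=0$. We use induction on $r$. The case $r=0$ holds because $-\dv g\leq\pol\cG$.

The weights $(t_g)$ of the combinations with $\ord_{S_1}\geq0$ form a rational polytope. Let $\cG^+$ be the set of combinations given by its vertices. Let $\cG'$ consist of the restrictions to $S_1$ of the members of $\cG^+$ of order zero. Put $Q=P_0+\pol\cG^+$. Its coefficient on $S_1$ is zero, and $Q|_{S_1}=P_0|_{S_1}+\pol\cG'$.

The semi-ample divisor $Q$ is big. Indeed, among the ratios of sections of its multiples there are $r$ functions with independent values of $\nu$, coming from $\cG^+$. There are also $n-r$ functions with algebraically independent restrictions to $S_r$, coming from $P_0$. Together they are algebraically independent.

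The set $\conv\nu(\cG')$ is the slice of $\conv\nu(\cG)$ at first coordinate zero, and $g|_{S_1}$ is a combination of $\cG'$. By induction, the given form lifts to $\cH(Q|_{S_1})$. Take a model $Y$ on which all the divisors involved have snc support. Since $H^1(K_Y+\lceil Q\rceil)=0$, the form lifts further to a section of $K_Y+S_1+\lceil Q\rceil$. Finally, $\pol\cG\geq\pol\cG^+$, and $\pol\cG$ has positive coefficient on $S_1$. Hence $S_1+\lceil Q\rceil\leq\lceil P_0+\pol\cG\rceil$.
\end{proof}

\begin{cor}\label{count}
Let $U$ and $U'$ be nonzero finite-dimensional subspaces of $\cK$ with $1\in U$. Suppose that $\bC(U)$ has transcendence degree $r\geq1$ and that $U'$ is algebraic over $\bC(U)$. Let $P_0$ be semi-ample and big, and assume that $r=n$ or $h(P_0)>0$. Then for every integer $b\geq1$,
$$
h\Big(P_0+\frac1b\pol U'+(r+1)\pol U\Big)\geq\frac{\dim U'}{b^r}.
$$
\end{cor}
\begin{proof}
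Let $Y\to Z$ be a morphism of models, where $\bC(Z)$ is the algebraic closure of $\bC(U)$ in $\cK$. At a general point of $Z$ there are local coordinates $z_1,\dots,z_r\in U$. They define a flag ending with the fiber $F$, and $h(P_0|_F)>0$. Elements of $\bC(Z)^*$ have constant leading coefficients. Hence $\cA=\nu(U'\setminus0)$ has $\dim U'$ elements.

Choose $g_a\in U'$ with $\nu(g_a)=a$ for each $a\in\cA$. Let $\cG$ consist of all $g_a^{1/b}$ and $g_a^{1/b}z_i^{r+1}$. The points $\lfloor a/b\rfloor+(1,\dots,1)$ are interior to $\conv\nu(\cG)$, and there are at least $|\cA|/b^r$ of them. Apply Lemma \ref{lift} to each.
\end{proof}

\subsection{Sumsets}
We write $m\cA$ for the set of sums of $m$ elements of $\cA$.

\begin{lem}\label{sumset}
Let $\cA$ be a finite subset of $\bQ^r$ which contains $0$ and spans $\bQ^r$. Then there is a basis $a_1,\dots,a_r\in\cA$ such that $\cA$ meets at least $|\cA|/3^r$ cosets of $\sum\bZ a_i$. Moreover, $|m\cA|\geq m^r|\cA|/(3^rr!)$ for all $m\geq1$.
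\end{lem}
\begin{proof}
Maximize $|\det(a_1,\dots,a_r)|$. By Cramer's rule, the coordinates of the points of $\cA$ in this basis lie in $[-1,1]$. So each coset contains at most $3^r$ of them. Now take one point of $\cA$ from each coset that meets $\cA$, and add to it any sum of at most $m-1$ of the $a_i$.
\end{proof}

Let $H$ be effective, free, and big. Using the flag of Corollary \ref{count} with $U=U'=H^0(H)$, we obtain
\begin{equation}\label{growth}
h^0(mH)\geq m^nh^0(H)/(3^nn!).
\end{equation}

\subsection{Monomial valuations}
Let $f=(f_1,\dots,f_n)$ be algebraically independent elements of $\cK$. Let $\Sk(f)$ be the set of real valuations of $\cK$ whose restriction to $\bC(f)$ is monomial in $f$. Such sets are studied in \cite{Du}; we need only the following elementary facts.

Fix a model on which the divisors of the $f_i$ are supported in an snc divisor. A \emph{chart} is a point at which $n$ components $x_1=0,\dots,x_n=0$ meet and at which the matrix $(\ord_{x_l}f_i)$ is invertible. There are finitely many charts. Let $\sigma$ be the cone of valuations that are monomial in $x$. The map $u\mapsto u(f)$ identifies $\sigma$ with a simplicial cone in $\bR^n$.

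The linear functions $u\mapsto u(x_l)$ generate a lattice $\Lambda_\sigma$ with $\bZ^n\subset\Lambda_\sigma\subset\bQ^n$. For $g\in\cK^*$, the function $u\mapsto u(g)$ is continuous and piecewise linear on $\sigma$, with finitely many slopes, all in $\Lambda_\sigma$. Call $u$ \emph{generic} if the $u(f_i)$ are linearly independent over $\bQ$. Generic valuations lie in $\Sk(f)$, so $\sigma\subset\Sk(f)$ by continuity.

\begin{lem}\label{path}
Let $u_0\in\Sk(f)$, and let $w_s$, $0\leq s\leq1$, be a line segment in $\bR^n$ with $w_0=u_0(f)$. Then there is a path $u_s$ starting at $u_0$, with $u_s(f)=w_s$, which consists of finitely many segments, each in the cone of a chart.
\end{lem}
\begin{proof}
Order the monomials in $f$ lexicographically by the weights $w_0$, $w_1-w_0$, $e_1,\dots,e_n$. This gives a valuation of $\bC(f)$ refining the restriction of $u_0$. Extend the induced valuation of the residue field to the residue field of $u_0$, and compose it with $u_0$. We get a refinement $\tilde u$ of $u_0$ for which the $\tilde u(f_i)$ are independent.

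These values are integral combinations of the values of the local equations $x_l$ of the components through the center of $\tilde u$. Hence the center is a chart, and the $\tilde u(x_l)$ are independent. It follows that $\tilde u$, and so $u_0$, is monomial in $x$. Since $\tilde u(x_l)>0$, the cone of this chart contains $w_s$ for small $s\geq0$.

Follow the segment to its last point in this cone, and repeat. By convexity no chart is used twice.
\end{proof}

Write $d\log f=\bigwedge_i df_i/f_i$. For $u\in\Sk(f)$, put $u(\psi)=u(\psi/d\log f)$. In a chart, $d\log f$ is a unit multiple of $d\log x$, and the operators $x_l\partial/\partial x_l$ do not decrease $u$. Thus $u(d\log f')\geq0$ for every $n$-tuple $f'$. By symmetry, $u(\psi)$ does not depend on the choice of $f$ with $u\in\Sk(f)$. It agrees with the earlier definition when $u=\ord_E$.

\section{Reduction to an adapted polarization}\label{sec red}
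In this section we prove Theorem \ref{reduction}. The letters $C$ and $c$ denote positive constants depending only on $n$ and $\rho$. Besides the existence of minimal models and Mori fiber spaces \cite{BCHM}, we use two known results.

\begin{thm}[{a consequence of \cite[Theorems 1.1 and 1.5]{HMX}}]\label{acc}
There is an integer $k\geq4$, depending only on $n$, with the following properties. Let $\Sigma\neq0$ be a reduced divisor on a normal projective variety $Y$ of dimension at most $n$.
\begin{enumerate}
\item If $Y$ is $\bQ$-factorial and $(Y,(1-2/k)\Sigma)$ is lc, then $(Y,\Sigma)$ is lc.
\item If $(Y,s\Sigma)$ is lc and $K_Y+s\Sigma\equiv0$, then $s\notin(1-2/k,1)$.
\end{enumerate}
\end{thm}

\begin{thm}[{\cite[Theorem 1.1]{Bi3}}]\label{birkar}
Let $Y$ be a projective $\epsilon_0$-lc variety of dimension $n$. Let $N$ be a nef and big integral divisor such that $N-K_Y$ is pseudo-effective. Then $|mN|$ is birational for some $m$ depending only on $n$ and $\epsilon_0$.
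\end{thm}

We may assume that $X$ is $\bQ$-factorial. Fix a nonzero form $\theta$, take $K_X=\dv_X\theta$, and put
$$
L=D-K_X,\qquad L'=L+D,\qquad M=L-B.
$$
As $L$ is big, $L-E$ is ample for some $E\geq0$. Replace $B$ by $(1-\eta)B+\eta E$ with $\eta>0$ small and rational, and replace $\epsilon$ by $\epsilon/2$. Then $M$ is ample and $(X,B)$ is $\epsilon$-lc.

In the next lemma we pass to a model whose singularities do not depend on $\epsilon$. The use of Theorem \ref{acc} on a Mori fiber space is an idea from \cite{HMX}.

\begin{lem}\label{m0}
There is an integral divisor $N_0\geq0$ on $X$ such that $|N_0|$ is generically finite and $N_0\preceq mL'$ for some positive integer $m\leq C/\epsilon$.
\end{lem}
\begin{proof}
Put $t=\lceil1/\epsilon\rceil$. Write $B=B'+B''$, where $B'$ is the part with coefficients greater than $1/(2t+2)$. Let $\pi:Y\to X$ be a log resolution. Let $\Sigma$ be the reduced sum of the exceptional divisors and the components of $\pi_*^{-1}B'$. Put $\Theta=\pi_*^{-1}B''+\pi^*M$. This divisor is big, its fractional part is supported on $\Sigma$, and
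\begin{equation}\label{eff}
K_Y+(1-\epsilon)\Sigma+\Theta\geq\pi^*D\geq0.
\end{equation}

We claim that $K_Y+(1-2/k)\Sigma+t\Theta$ is pseudo-effective. Suppose not. It is $\bQ$-linearly equivalent to the log canonical divisor of a klt pair, so its MMP ends with a Mori fiber space $Y'\to Z$. Keep the same letters for push-forwards. Let $\gamma$ be a general complete intersection curve in a general fiber. Then $(K_{Y'}+(1-2/k)\Sigma)\cdot\gamma<0$, and Theorem \ref{acc} gives $(K_{Y'}+\Sigma)\cdot\gamma\leq0$. By \eqref{eff},
$$
t\Theta\cdot\gamma\geq-t(K_{Y'}+\Sigma)\cdot\gamma+t\epsilon\,\Sigma\cdot\gamma\geq-K_{Y'}\cdot\gamma.
$$
This contradicts $(K_{Y'}+(1-2/k)\Sigma+t\Theta)\cdot\gamma<0$, and proves the claim.

It follows that
$$
N_Y=K_Y+(1-2/k)\Sigma+\tfrac1k\lceil k(t+1)\Theta\rceil
$$
is big. Also $kN_Y$ is integral, and $N_Y\sim_\bQ K_Y+\Delta$ for an snc boundary $\Delta$ with coefficients at most $1-1/k$. Apply Theorem \ref{birkar}, with $\epsilon_0=1/k$, to the push-forward of $kN_Y$ on a minimal model of $(Y,\Delta)$. We find that $|m'kN_Y|$ is birational for some $m'$ depending only on $n$.

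Since $\pi_*\Sigma\leq(2t+2)B\preceq(2t+2)L$, we have
$$
\pi_*N_Y\leq K_X+\pi_*\Sigma+(t+1)L\preceq(3t+2)L'.
$$
Take $N_0\in|m'k\pi_*N_Y|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reduction}]
Choose $N_0$ as in Lemma \ref{m0} with $m=m_0$ as small as possible. Put $P=\frac1b\pol H^0(bL)$ with $b$ sufficiently divisible. Then $P\geq M$, the push-forward of $P$ to $X$ is at most $L$, and $P^n\geq\frac12\Vol(L)$ by Fujita approximation.

The number $u(\theta)+u(M)$ is the sum of $u(D)$ and the log discrepancy of $u$ with respect to $(X,B)$. So $\theta$ has the required depth. For an integer $l\geq1$ we have $\cH(lP)\subset\theta\cdot H^0(K_X+lL)$ and $K_X+lL\preceq lL'$. This gives $h(P)\leq h^0(D)$, and (3) follows from the minimality of $m_0$.

Apply Corollary \ref{count} with $U=H^0(N_0)$, $U'=H^0(b'm_0L)$, and $P_0=\pol U$. Letting $b'\to\infty$ gives
$$
h^0(K_X+m_0L+(n+2)N_0)\geq m_0^n\Vol(L)/n!.
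$$
Take $N\in|K_X+m_0L+(n+3)N_0|$ and put $H=\pol H^0(N)$. Then $H$ is effective, free, and big, and
$$
(n+1)H^n\geq h^0(H)\geq m_0^n\Vol(L)/n!.
$$
This completes the proof of (1).

We have $N\preceq(n+4)m_0L'$. By \eqref{rho},
\begin{align*}
(H+m_0P)^n&\leq\Vol(N+m_0L)\leq Cm_0^n\Vol(L),\\
h(P+(n+1)H)&\leq h^0(D+(n+1)N)\\
&\leq\Vol(D+(n+1)N)+n\leq Cm_0^n\Vol(L)+n.
\end{align*}
Hence $H$ is $C$-adapted. Moreover, $H^n$ and $(m_0P)^n$ are both at least $c(H+m_0P)^n$. So (2) follows from \eqref{siu}.
\end{proof}

\section{Thresholds of deep forms}\label{sec thr}
In this section we prove Theorem \ref{threshold}. Constants depend only on $n$ and $C_0$. Put
$$
V=H^n,\qquad R_m=H^0(mH),\qquad A(u)=u(\theta)+u(P).
$$
Enlarging $\Gamma$, we may assume that $\Gamma\sim_\bQ H$. Subtract a small effective divisor from $P$ and halve $\epsilon$. We may then assume that $P$ is ample on a model $Y$ on which $P$, $\Gamma$, and $\dv\theta$ together have snc support. We may also replace $H$ by a general member of $|H|$.

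Let $\tau$ be the minimum of $A(u)/u(\Gamma)$ over the components of $\Gamma$ on $Y$. Suppose it is attained at $v=\ord_S$. Then $A(u)\geq\tau u(\Gamma)$ for all $u$, so we must show that $\tau\geq c\,\epsilon^n/V$. We may assume that $\tau<1$. Replacing $(\theta,P)$ by $(g\theta,P-\dv g)$ for a suitable $g\in\cK^*$, we may also assume that $v(\theta)=0$.

\begin{claim}\label{visible}
There are an integer $d$, depending only on $n$ and $C_0$, and an $n$-tuple $f'$ of elements of $R_d$ such that $v\in\Sk(f')$.
\end{claim}
\begin{proof}
Let $\Sigma$ be the sum of the components of $\Gamma$ other than $S$. For small rational $\eta_1>0$, the divisor $P_0=P+H-\tau\Gamma+\eta_1\Sigma$ is ample. We have $P_0\leq P+H$, with strict inequality along $S$. The snc divisor $\dv\theta+P_0$ has coefficient $-1$ on $S$, and its other coefficients are greater than $-1$.

Let $t$ be the coordinate on $\mathbb A^1$. Blow up $S\times0$ in $Y\times\mathbb A^1$, with exceptional divisor $S'$. Let $T$ be the sum of the strict transforms of $S\times\mathbb A^1$ and $Y\times0$. Thus $T$ is the pull-back of $S$ plus $\dv t-2S'$. For small rational $\eta_2>0$, the divisor $\mathcal P=P_0+\eta_2T$ is therefore ample over $\mathbb A^1$. The snc divisor $\dv(\theta\wedge dt/t)+\mathcal P$ has coefficient $-1$ on $S'$, and its other coefficients are greater than $-1$. Taking the residue shows that $h(\mathcal P|_{S'})>0$.

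For $g\in\cK^*$, put $\ini(g)=(t^{-v(g)}g)|_{S'}$. This is the initial form of $g$ with respect to $v$. For a finite-dimensional space $U\subset\cK$, the span $\ini(U)$ of the initial forms has dimension $\dim U$. Let $r(m)$ be the transcendence degree of $\bC(\ini(R_m))$. We have $r(1)\geq1$, and we need $r(d)=n$.

Suppose that $r(m)=r(bm)=r<n$. Choose a basis of $R_m$ whose initial forms are a basis of $\ini(R_m)$. Let $\cG_m$ consist of the functions $t^{-v(g)}g$ for $g$ in this basis, and define $\cG_{bm}$ likewise. Put
$$
\mathcal Q=\mathcal P+\tfrac1b\pol\cG_{bm}+(r+1)\pol\cG_m.
$$
Corollary \ref{count} on $S'$ and \eqref{growth} give
$$
h(\mathcal Q|_{S'})\geq b^{-r}\dim R_{bm}\geq c\,b\,V.
$$

On a log resolution, $\mathcal Q$ is nef and big over $\mathbb A^1$. By relative Kawamata--Viehweg vanishing, every element of $\cH(\mathcal Q|_{S'})$ is the residue of a form $g\,\theta\wedge dt/t$ with poles bounded by $S'+\lceil\mathcal Q\rceil$. Over $t\neq0$ we have $\mathcal Q\leq P+m'H$, where $m'=1+(r+2)m$. Therefore $g=\sum_ig_it^i$ is a Laurent polynomial with coefficients in $U=\theta^{-1}\cH(P+m'H)$.

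Since $\min_i(v(g_i)+i)=\ord_{S'}g\geq0$, the restriction $g|_{S'}$ lies in $\ini(U)$. By Lemma \ref{adapted}, $h(\mathcal Q|_{S'})\leq\dim U\leq C(m)V$. So $b$ is bounded in terms of $n$, $C_0$, and $m$. For a larger $b$ the transcendence degree must increase, and it can increase at most $n-1$ times.
\end{proof}

By Lemma \ref{path}, $v$ lies in the cone of a chart for $f'$. Take a generic valuation $u_0$ in this cone, so close to $v$ that
\begin{equation}\label{near}
A(u_0)\leq2\tau\,u_0(\Gamma).
\end{equation}
The residue field of $u_0$ is $\bC$. Hence $u_0(R_d\setminus0)$ has $\dim R_d\geq cV$ elements, and it spans a $\bQ$-vector space of dimension $n$. Choose $f_1,\dots,f_n\in R_d$ whose values form a basis as in Lemma \ref{sumset}. From now on we work in $\Sk(f)$, which contains $u_0$.

For generic $u\in\Sk(f)$ and $g\in\cK^*$, define $\nu_u(g)\in\bQ^n$ by $u(g)=\langle\nu_u(g),u(f)\rangle$. Put $\Lambda_u=\nu_u(\cK^*)$. This is the lattice $\Lambda_\sigma$ of any chart whose cone contains $u$. Put $\deg g=\pol\{1,g\}\cdot H^{n-1}$, so that $\deg g\leq mV$ for $g\in R_m$. Then
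\begin{equation}\label{index}
[\Lambda_u:\bZ^n]\cdot\|\nu_u(g)\|_\infty\leq d^{n-1}\deg g.
\end{equation}
Indeed, suppose that the norm is nonzero and is attained at the first coordinate. The left-hand side is then the ramification index of $u$ over $\bC(g,f_2,\dots,f_n)$. It is at most the degree of $\cK$ over this field, which is at most $\pol\{1,g\}\cdot(dH)^{n-1}$.

Taking $g=f_1$ gives $[\Lambda_u:\bZ^n]\leq d^nV$. Let $\Lambda$ be the group generated by $\nu_{u_0}(R_d\setminus0)$. By the choice of $f$, we have $[\Lambda:\bZ^n]\geq cV$. So there is a constant integer $N$ such that, with $\Lambda'=\frac1N\Lambda$, every generic $u$ satisfies
\begin{equation}\label{short}
\Lambda\subset\Lambda_u\quad\Longrightarrow\quad\Lambda_u\subset\Lambda'\ \text{ and }\ \|\nu_u(g)\|_\infty\leq C_1\frac{\deg g}{V}\ \text{ for all }g\in\cK^*.
\end{equation}
Fix a constant integer $m$ so large that
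\begin{equation}\label{m}
m^{n+1}\dim R_d>3^{2n}(2n)!\dim R_{md}.
\end{equation}
This is possible because $\dim R_{md}\leq(md)^nV+n$. Call a vector $\ell\in\Lambda'$ \emph{short} if $\|\ell\|_\infty\leq2C_1md$.

Let $\eta=c_1\epsilon$, where the constant $c_1>0$ is small enough that $\eta<1$ and $2C_1md\,\eta<1$. The dual lattice of $\Lambda'$ has index at most $CV$ in $\bZ^n$. Apply Minkowski's convex body theorem to the $\eta$-neighborhood of a symmetric segment in the line $\bR\,u_0(f)$. After rescaling $u_0$ by a positive number, which preserves \eqref{near}, we obtain a nonzero $w_1$ in this dual lattice with
\begin{equation}\label{mink}
\|w_1-w_0\|_1\leq\eta,\qquad\|w_0\|_1\leq CV/\eta^{n-1},\qquad\text{where }w_0=u_0(f).
\end{equation}
Put $w_s=(1-s)w_0+sw_1$. Then
\begin{equation}\label{wall}
\langle\ell,w_s\rangle\neq0\quad\text{for every short }\ell\neq0\text{ and all }0\leq s<1.
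\end{equation}
Indeed, $\langle\ell,w_s\rangle=\langle\ell,w_1\rangle+(1-s)\langle\ell,w_0-w_1\rangle$. The first term is an integer and the second has absolute value less than $1$. If their sum vanishes, then both vanish. This gives $\langle\ell,w_0\rangle=0$, so $\ell=0$.

Lift $w_s$ to a path $u_s$ by Lemma \ref{path}. The valuation $u_s$ is generic for all but countably many $s$. For these $s$, write $\nu_s=\nu_{u_s}$.

\begin{claim}\label{lattice}
If $u_s$ is generic, then $\Lambda\subset\Lambda_{u_s}$.
\end{claim}
\begin{proof}
Take a basis $g_1,g_2,\dots$ of $R_{md}$ with strictly increasing values of $u_0$. Divide $[0,1]$ into finitely many intervals, on each of which the path stays in one cone and every $\nu_s(g_i)$ is constant. We show by induction on the intervals that $\nu_s(g_i)=\nu_0(g_i)$ for all $i$, and that $\Lambda\subset\Lambda_{u_s}$.

Let $s_0<1$ be the left endpoint of an interval. By induction and continuity, $u_{s_0}(g_i)=\langle\nu_0(g_i),w_{s_0}\rangle$. The differences of the vectors $\nu_0(g_i)$ are short by \eqref{short}. So \eqref{wall} shows that the values $u_{s_0}(g_i)$ are strictly increasing. The same then holds for a generic $u_s$ with $s$ slightly larger than $s_0$.

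For $0\neq g\in R_{md}$, the pair $(\nu_0(g),\nu_s(g))$ is therefore determined by the first basis element occurring in $g$. Hence the set
$$
\cA=\{(\nu_0(g),\nu_s(g))\mid 0\neq g\in R_d\}\subset\bQ^{2n}
$$
satisfies $|\cA|=\dim R_d$ and $|m\cA|\leq\dim R_{md}$. By Lemma \ref{sumset} and \eqref{m}, its span has dimension at most $n$. The functions $f_i$ give $(e_i,e_i)\in\cA$, so $\cA$ lies in the diagonal. Thus $\nu_s=\nu_0$ on $R_d$, and $\Lambda\subset\Lambda_{u_s}$.

Now \eqref{short} shows that $\nu_s(g_i)-\nu_0(g_i)$ is short. By continuity it is orthogonal to $w_{s_0}$, so it is zero by \eqref{wall}.
\end{proof}

By Claim \ref{lattice}, \eqref{short}, and \eqref{mink}, every $g\in\cK^*$ satisfies
\begin{equation}\label{lip}
|u_1(g)-u_0(g)|\leq C_1\eta\,\frac{\deg g}{V},\qquad|u_0(g)|\leq C\,\frac{\deg g}{\eta^{n-1}}.
\end{equation}
The last cone $\sigma$ of the path has $\Lambda_\sigma\subset\Lambda'$. So $u_1$ is a nontrivial monomial valuation with integral weights. It is thus a positive integer multiple of some $\ord_E$, and $A(u_1)\geq\epsilon$.

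Take $l$ with $lP$ free, and $g\in H^0(lP)$ with $u_1(g)=-l\,u_1(P)$. Put $\phi=(\theta/d\log f)^l/g$. Then $u_1(\phi)=lA(u_1)$ and $u_0(\phi)\leq lA(u_0)$. On $Y$ we have
$$
\dv\phi\leq l(\dv\theta+\lceil P\rceil)+l\sum_i\big((\dv f_i)^++(\dv f_i)^-\big).
$$
The right-hand side is effective. By Lemma \ref{adapted}, $\deg\phi\leq ClV$. So \eqref{lip} gives $A(u_0)\geq\epsilon-C_2\eta$, where $C_2$ does not depend on $c_1$. We choose $c_1\leq1/(2C_2)$, so that $A(u_0)\geq\epsilon/2$.

Finally, write $\Gamma=H+\frac1{l'}\dv g'$ with $g'\in R_{l'}$. We have $u_0(H)=-u_0(g'')$ for some $g''\in R_1$. The second inequality of \eqref{lip} gives $u_0(\Gamma)\leq CV/\epsilon^{n-1}$. By \eqref{near}, $\tau\geq c\,\epsilon^n/V$. This proves Theorem \ref{threshold}.

\section{The volume inequality}\label{sec main}
In this section we prove Theorem \ref{main} and Corollary \ref{cor}. We may assume that $D-K_X$ is big. Take $P$, $\theta$, $H$, and $m_0$ from Theorem \ref{reduction}, and rename $\epsilon/2$ as $\epsilon$. Constants depend only on $n$ and $\rho$.

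There are an integer $\alpha=Cm_0$ and a $\bQ$-function $g_0$ with
\begin{equation}\label{alpha}
\alpha P+\dv g_0\geq H,\qquad\alpha P\preceq CH,\qquad\alpha\leq C/\epsilon.
\end{equation}
Put $N=\pol(\theta^{-1}\cH(P+(n+1)H))$. By Lemma \ref{adapted}, $N\preceq CH$. Fix a model $Y$ carrying all these divisors.

\subsection{Successive minima and covering families}
For $x\in Y$ and $t\geq0$, let $\mathbf B_x(t)$ be the common zero locus of all sections $s$ of multiples $kH$ with $\mult_xs>kt$. Following \cite{AI}, with the order of the indices reversed, put
$$
\mu_i=\inf\{t\mid\dim_x\mathbf B_x(t)\geq i\},\qquad1\leq i\leq n.
$$
These numbers are finite and take the same values at all very general points $x$; we use those values. As $H$ is free and big, $1\leq\mu_1\leq\dots\leq\mu_n$. We need the differentiation lemma of Ein, K\"uchle, and Lazarsfeld in the following form.

\begin{lem}[\cite{EKL,Na,AI}]\label{ekl}
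Let $x$ be very general and let $T$ be a component of $\mathbf B_x(t)$ through $x$. Then every section $s$ of $kH$ satisfies $\mult_Ts\geq\mult_xs-kt$.
\end{lem}

Fix $0\leq j<n$ such that $j=0$ or $\mu_{j+1}>4\mu_j$. Put $r=n-j$ and $\Pi=\mu_{j+1}\cdots\mu_n$.

\begin{lem}\label{cover}
Through a very general point $x$ there is a $j$-dimensional subvariety $G$ with $\Pi\,(H^j\cdot G)\leq4^nH^n$.
\end{lem}
\begin{proof}
If $j=0$, let $G=\{x\}$. Otherwise let $G$ be a $j$-dimensional component of $\mathbf B_x(\mu_{j+1}/4)$ through $x$.

We have $\dim_x\mathbf B_x(\mu_i/2)<i$. So we can choose successively effective divisors $D_n,\dots,D_{j+1}\sim_\bQ H$, with $\mult_xD_i>\mu_i/2$, which meet properly near $x$. By Lemma \ref{ekl}, $\mult_GD_i\geq\mu_i/4$. Intersect these divisors one at a time, discarding the components which do not contain $G$. Since $H$ is nef, we get $H^n\geq4^{-r}\Pi\,(H^j\cdot G)$.
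\end{proof}

The Hilbert scheme has countably many components, so there is a covering family of subvarieties satisfying this inequality. Cut down its base and resolve. We get smooth projective varieties $\tilde Y$ and $Z$, a generically finite morphism $\tilde Y\to Y$, and a fibration $\tilde Y\to Z$. A very general fiber $F$ maps birationally onto a subvariety $G$ of the family. Put $V=H^j\cdot F$. When $j=0$ we take $\tilde Y=Z=Y$.

The divisors $P|_F$ and $H|_F$ are big, and the relations $\preceq$ above restrict to $F$. Under a generically finite pull-back, $u(\theta)+u(P)$ is multiplied by a ramification index. Hence $\theta$ is $\epsilon$-deep on $\tilde Y$. Adjunction on a log resolution gives a form $\theta_F$ which is $\epsilon$-deep in $P|_F$.

The morphism $\tilde Y\to Y$ is \'etale at the generic point of $F$. So the graded ring of $\mathcal O_{Y,G}$ is $\bC(F)[\zeta_1,\dots,\zeta_r]$, where the $\zeta_i$ are general local coordinates on $Z$. The exceptional divisor $S_1$ of the blow-up of $G$ is birational to $F\times\mathbb P^{r-1}$. Complete it to a flag for $\bC(Y)$ by
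$$
S_{i+1}=\{\zeta_1=\dots=\zeta_i=0\},\qquad 1\leq i<r,
$$
so that $S_r=F$. Choose uniformizers with leading forms $\zeta_r,\zeta_1/\zeta_r,\dots,\zeta_{r-1}/\zeta_r$. Expanding along the smooth fiber $F$ shows that $\lead$ maps $H^0(H)\setminus0$ into $H^0(H|_F)$, and $H^0(N)\setminus0$ into $H^0(N|_F)$.

Put $\cA=\nu(H^0(H)\setminus0)$ and $(\beta_1,\dots,\beta_r)=(\mu_n,\mu_{j+1},\dots,\mu_{n-1})$.

\begin{lem}\label{box}
We have $\cA\subset\prod_i[0,2\beta_i]$. In particular, $|\cA|\leq3^r\Pi$.
\end{lem}
\begin{proof}
Let $\nu(s)=(p,a_1,\dots,a_{r-1})$. Then $p=\mult_Gs\leq2\mu_n$, since $\mathbf B_x(2\mu_n)=Y$ for very general $x\in G$.

Fix $1\leq l<r$ and put $t=2\mu_{j+l}$. Consider the closed set of points $y$ such that $\mult_ys'\geq\mult_Gs'-t$ for all nonzero sections $s'$ of $H$. By Lemma \ref{ekl}, it has dimension at least $j+l$ at very general points of $G$. So it has a component $T\supset G$ of dimension at least $j+l$.

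The tangent cone of $T$ at the generic point of $G$ has dimension at least $l$. The leading form $\bar s$ of $s$ has multiplicity at least $p-t$ at every point of this cone, because the derivatives of $s$ of order less than $p-t$ vanish on $T$.

The general linear form $\zeta_1$ does not vanish on a component of the cone. Hence the same bound holds for $\bar s/\zeta_1^{a_1}$, and for its restriction to $\zeta_1=0$. After $l$ such steps we obtain a nonzero form of degree $p-a_1-\dots-a_l$ with multiplicity at least $p-t$ at the origin. Therefore $a_1+\dots+a_l\leq t$.
\end{proof}

For $j=0$ we have $|\cA|=h^0(H)\geq cH^n$. Lemmas \ref{box} and \ref{cover} therefore give, for any $j$ as above,
\begin{equation}\label{product}
H^n\leq C\mu_1\cdots\mu_n,\qquad V\leq C\mu_1\cdots\mu_j.
\end{equation}
The first inequality is also a case of the volume estimate in \cite{AI}.

\begin{lem}\label{fiber}
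Suppose that $\mu_{j+1}$ is larger than a suitable constant. Then there is a point $a\in\cA$ with
$$
a+\prod_i[-c\beta_i,c\beta_i]\subset\conv\cA.
$$
If $j\geq1$, then $H|_F$ is $C$-adapted to $P|_F$.
\end{lem}
\begin{proof}
By Lemma \ref{cover},
$$
cV\Pi\leq h^0(H)\leq|\cA|\,h^0(H|_F).
$$
Since $|\cA|\leq3^r\Pi$ and $h^0(H|_F)\leq V+j$, we get $|\cA|\geq c\,\Pi$ and $h^0(H|_F)\geq cV$.

For each $i$, discard the first and the last $\lceil c'\beta_i\rceil$ points of $\cA$ on every line parallel to $e_i$. This removes at most $2r3^r(c'+1/\mu_{j+1})\Pi$ points. If $c'$ is a small constant and $\mu_{j+1}$ is large, some point $a$ remains. Then $a\pm c'\beta_ie_i\in\conv\cA$ for all $i$, which proves the first assertion.

Let $\cG\subset H^0(H)$ be a set of representatives for $\cA$, and let $g\in\cG$ represent $a$. Apply Lemma \ref{lift} with $P_0=P+(j+1)H$. Every nonzero element of $\lead(g)\,\cH(P_0|_F)$ is the leading coefficient of a form in $\cH(P+(j+2)H)\subset\theta\cdot H^0(N)$. By \eqref{h0},
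$$
h(P_0|_F)\leq h^0(N|_F)\leq CV.\qedhere
$$
\end{proof}

\subsection{Counting sections}
\begin{proof}[Proof of Theorem \ref{main}]
Put $\xi_i=\epsilon^{-i}\mu_1\cdots\mu_i$, with $\xi_0=1$. Let $\kappa\geq4$ be a large constant. Let $j$ be the least index with $\mu_{j+1}>\kappa\xi_j$, and put $j=n$ if there is none. For $i<j$ we have $\xi_{i+1}\leq(\kappa/\epsilon)\xi_i^2$. Hence
\begin{equation}\label{xi}
\xi_j\leq(\kappa/\epsilon)^{2^j-1}.
\end{equation}
We will prove that, with $r=n-j$,
\begin{equation}\label{goal}
H^n\leq C\epsilon^j\xi_j^{r+1}h(P).
\end{equation}
For $j=n$ this follows from \eqref{product}, because $\theta\in\cH(P)$. So assume that $j<n$. Then the previous subsection applies, including Lemma \ref{fiber}. Let $\cG\subset H^0(H)$ be a set of representatives for $\cA$. For rational $\delta>0$, put $\cG_\delta=\{(g_0g)^\delta\mid g\in\cG\}$. As $F$ is general, $\nu(g_0)=0$. By \eqref{alpha},
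$$
\pol\cG_\delta\leq\delta\alpha P,\qquad\nu(\cG_\delta)=\delta\cdot\cA,
$$
where $\delta\cdot\cA$ is the dilate of $\cA$.

We first show that $\alpha\leq C\xi_j$. If $j\geq1$, this holds because $\xi_j\geq1/\epsilon$. Suppose that $j=0$. By Lemma \ref{fiber}, for some rational $\delta\leq C/\mu_1$ the interior of $\delta\conv\cA$ contains $n+1$ affinely independent lattice points. Put $l=\lfloor\delta\alpha\rfloor+1$. Lemma \ref{lift}, with $P_0=(l-\delta\alpha)P$, gives forms in $\cH(lP)$ having these values of $\nu$. They define a generically finite map. By Theorem \ref{reduction}(3), $m_0\leq l\leq Cm_0/\kappa+1$. So $m_0\leq2$ for large $\kappa$, and $\alpha\leq C$.

Now choose a rational $\delta$ between $c_2/(2\xi_j)$ and $c_2/\xi_j$, where $c_2$ is a small constant independent of $\kappa$. Then $\delta\alpha<1$. Put $P_0=(1-\delta\alpha)P$.

Let $a'$ be a lattice point in the interior of $\delta\conv\cA$. Choose a combination $g$ of $\cG_\delta$ with $\nu(g)=a'$. The divisor
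$$
\Gamma=\delta\alpha P|_F+\dv\lead(g)
$$
is effective, and $\Gamma\preceq C\delta H|_F$. By \eqref{product}, $\epsilon^j/V\geq c/\xi_j$. If $j\geq1$ and $c_2$ is small enough, Theorem \ref{threshold} on $F$ gives $u(\theta_F)+u(P|_F)>u(\Gamma)$ for all $u$. In other words,
$$
\theta_F\in\cH(P|_F-\Gamma)=\cH(P_0|_F-\dv\lead(g)).
$$
For $j=0$ this is automatic. By Lemma \ref{lift}, $\cH(P)$ contains a form with $\nu=a'$.

We have $\delta\beta_i\geq c_2\kappa/2$ for all $i$. So for large $\kappa$, Lemma \ref{fiber} provides at least $c\,\delta^r\Pi$ such points $a'$. Therefore $\Pi\leq C\xi_j^rh(P)$, and \eqref{goal} follows from \eqref{product}.

By \eqref{xi} and \eqref{goal}, we have $H^n\leq C\epsilon^{-e}h(P)$, where
$$
e=(r+1)(2^j-1)-j=(r+1)2^j-n-1\leq2^n-n-1.
$$
Theorem \ref{reduction}(1) completes the proof.
\end{proof}

\subsection{Applications and sharpness}
\begin{proof}[Proof of Corollary \ref{cor}]
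(1) We may assume that $X$ is $\bQ$-factorial and that $(X,B)$ is $\epsilon$-lc with $B$ big and $K_X+B\sim_\bQ0$. By \cite{BCHM}, a $D$-MMP ends with a model $X'$ on which $D'$ is nef. The pair $(X',B')$ is crepant to $(X,B)$. We have $h^0(D')=h^0(D)$ and $\Vol(D'-K_{X'})\geq\Vol(D-K_X)$. Apply Theorem \ref{main} on $X'$ with $\rho=2^n$.

(2) Take $\rho=2^n$ and note that $D^n\leq\Vol(D+B)=\Vol(D-K_X)$.

(3) Apply Theorem \ref{main} to the canonical model, with $B=0$, $D\in|2K_X|$, $\epsilon=1$, and $\rho=3^n$.

(4) Translate the polytope by a lattice vector so that $0$ is an interior point. Let $X$ be a smooth projective toric variety whose fan refines its normal fan. The polytope defines a nef invariant divisor $M$ with coefficients in $\frac1q\bZ_{>0}$. Put $B=\lceil M\rceil-M$ and $D=K_X+\lceil M\rceil$, where $-K_X$ is the toric boundary. Then $(X,B)$ is $\frac1q$-lc, $D\geq0$, and $h^0(D)=h$. Finally, $\Vol(D-K_X)\geq M^n$, which is $n!$ times the volume of the polytope.
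\end{proof}

\begin{example}[{cf. \cite{LZ,Am}}]\label{sharp}
Fix positive integers $q$ and $h$. Put $y_1=q$ and $y_{i+1}=y_i(y_i+1)$. Then
$$
\sum_{i<n}\frac{q}{y_i+1}=1-\frac q{y_n},\qquad\prod_{i<n}(y_i+1)=\frac{y_n}q,\qquad y_n\geq q^{2^{n-1}}.
$$
Consider the simplex with vertices $0$, $\frac{y_i+1}{q}e_i$ for $i<n$, and $\frac{(h+1)y_n}{q}e_n$. By the first identity, its interior lattice points are $(1,\dots,1,t)$ for $1\leq t\leq h$. The construction in the proof of Corollary \ref{cor}(4) gives a $\frac1q$-lc pair with $-K_X$ effective, $h^0(D)=h$, and
$$
\Vol(D-K_X)\geq\frac{(h+1)y_n^2}{q^{n+1}}\geq(h+1)\,q^{2^n-n-1}.
$$
\end{example}

\begin{thebibliography}{BCHM}
\bibitem[Al]{Al} V. Alexeev, \emph{Boundedness and $K^2$ for log surfaces}, Internat. J. Math. 5 (1994).
\bibitem[Am]{Am} F. Ambro, \emph{Variation of log canonical thresholds in linear systems}, Int. Math. Res. Not. (2016).
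\bibitem[AI]{AI} F. Ambro, A. Ito, \emph{Successive minima of line bundles}, Adv. Math. 365 (2020).
\bibitem[BDY]{BDY} P. Bie, P. Du, Z. Yu, \emph{Sharp polynomial upper bounds for anticanonical volumes}, arXiv:2610.10537.
\bibitem[Bi1]{Bi1} C. Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. 190 (2019).
\bibitem[Bi2]{Bi2} C. Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. 193 (2021).
\bibitem[Bi3]{Bi3} C. Birkar, \emph{Geometry of polarised varieties}, Publ. Math. IH\'ES 137 (2023).
\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
\bibitem[Du]{Du} A. Ducros, \emph{Espaces de Berkovich, polytopes, squelettes et mod\`eles}, Confluentes Math. 4 (2012).
\bibitem[EKL]{EKL} L. Ein, O. K\"uchle, R. Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. 42 (1995).
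\bibitem[HMX]{HMX} C. Hacon, J. McKernan, C. Xu, \emph{ACC for log canonical thresholds}, Ann. of Math. 180 (2014).
\bibitem[He]{He} D. Hensley, \emph{Lattice vertex polytopes with interior lattice points}, Pacific J. Math. 105 (1983).
\bibitem[Ji]{Ji} C. Jiang, \emph{Boundedness of anti-canonical volumes of singular log Fano threefolds}, arXiv:1411.6728.
\bibitem[JZ]{JZ} C. Jiang, Y. Zou, \emph{An effective upper bound for anti-canonical volumes of singular Fano threefolds}, arXiv:2304.06347.
\bibitem[Jiao]{Jiao} J. Jiao, \emph{Boundedness of minimal modifications}, arXiv:2610.05638.
\bibitem[KM]{KM} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.
\bibitem[LZ]{LZ} J. Lagarias, G. Ziegler, \emph{Bounds for lattice polytopes containing a fixed number of interior points in a sublattice}, Canad. J. Math. 43 (1991).
\bibitem[La]{La} R. Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.
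\bibitem[LM]{LM} R. Lazarsfeld, M. Musta\c{t}\u{a}, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).
\bibitem[Na]{Na} M. Nakamaye, \emph{Seshadri constants at very general points}, Trans. Amer. Math. Soc. 357 (2005).
\bibitem[Pi]{Pi} O. Pikhurko, \emph{Lattice points in lattice polytopes}, Mathematika 48 (2001).
\bibitem[Zou]{Zou} Y. Zou, \emph{Optimal upper bounds for anti-canonical volumes of singular toric Fano varieties}, arXiv:2407.19870.
\end{thebibliography}

\end{document}
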